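\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathsf e}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\En}{\mathcal E}
\newcommand{\Cc}{\mathcal C}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title{Kirszbraun's theorem for finite-dimensional targets\\ via posterior dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Lipschitz map from a subset of a Hilbert space into an $m$-dimensional normed space extends to the whole space with a loss of at most $\sqrt m$ in its Lipschitz constant, by the theorems of Kirszbraun and John. We show that this classical bound is not sharp: the loss is $O(m^{1/3})$ for every $m$-dimensional target. We treat the point at which the extension is evaluated as an unknown parameter, observe it with Gaussian noise, and smooth the given map by an elliptic equation weighted by the posterior distribution. The same construction gives the optimal trade-off between Lipschitz constant and error for almost extensions, when the Lipschitz constant is at least of order $m^{1/3}$. For subspaces of $\ell_\infty^N$ we obtain the bound $k^{1/4}$, up to powers of $\log(kN)$, where $k$ is the smaller of the dimensions of domain and target. In the other direction, we exhibit $m$-dimensional targets with loss of order at least $m^{1/4}$, and we raise the exponent in the lower bound for extension from $\ell_2^n$ into $\ell_q$ from $(q-2)/q^2$ to $(q-2)/(4q-4)$. The exact exponent for general $m$-dimensional targets remains undetermined between $1/4$ and $1/3$.
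\end{abstract}

\section{Introduction}

Lipschitz maps defined on subsets of a Hilbert space extend with no loss when the target is a Hilbert space (Kirszbraun \cite{Kir}) or $\ell_\infty^N$ (McShane \cite{McS}). For other targets a loss is in general unavoidable, and the Lipschitz extension problem asks for its size. Given a Hilbert space $H$ and a normed space $Z$, let $\ee(H,Z)$ be the infimum of those $K\ge1$ such that every $1$-Lipschitz map from a subset of $H$ into $Z$ has a $K$-Lipschitz extension to $H$. If $\dim Z=m$, two classical arguments give
\begin{equation}\label{classical}
\ee(H,Z)\le\sqrt m .
\end{equation}
One combines Kirszbraun's theorem with John's ellipsoid \cite{John}, and the other combines McShane's theorem with the projection of Kadec and Snobar \cite{KS}. Dimension-free bounds hold under geometric assumptions on $Z$, through the theory of metric Markov cotype (Ball \cite{Ball}, Mendel and Naor \cite{MN}), which now also covers $\ell_1$ \cite{OAI}. Without such assumptions we know of no improvement of the exponent in \eqref{classical}. The companion problem, in which the dimension of the domain is fixed, is a longstanding one. The supremum of $\ee(\ell_2^n,Z)$ over all Banach spaces $Z$ is at least of order $n^{1/4}$ (Mendel and Naor \cite{MN}, after Kalton \cite{Kal}) and at most of order $\sqrt n$ (Lee and Naor \cite{LN}). See Naor \cite{Naor24} and Naor and Rabani \cite{NR} for accounts of the subject.

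\subsection{Our contributions}

We settle whether \eqref{classical} is sharp: it is not, by a power of the dimension. For every $m$-dimensional normed space $Z$ we prove
\begin{equation}\label{main}
\ee(H,Z)\le 1400\,m^{1/3}.
\end{equation}
This follows from a theorem on almost extensions, whose trade-off between error and Lipschitz constant is optimal in its range. For subspaces $Z$ of $\ell_\infty^N$ we prove
\begin{equation}\label{mainpoly}
\ee(H,Z)\le C\,k^{1/4}\log^{3/2}(3kN),\qquad k=\min\{\dim H,\dim Z\}.
\end{equation}
For $H=\ell_2^n$, \eqref{mainpoly} improves the bound of Lee and Naor by a power of $n$ whenever $\log N\le n^{1/6-\varepsilon}$. We also give two lower bounds. Some $m$-dimensional $Z$ has $\ee(\ell_2,Z)\ge m^{1/4}/60$, and $\ee(\ell_2^n,\ell_q)\ge c_q\,n^{(q-2)/(4q-4)}$ for every $q>2$. We do not close the gap between $m^{1/4}$ and $m^{1/3}$, and we do not solve the problem on $\ell_2^n$ for arbitrary targets.

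Our use of posteriors is suggested by an idea of Dolera, Favaro and Mainini \cite{DFM} from Bayesian asymptotics. They show that a posterior distribution depends on the data in a Lipschitz way, in the Wasserstein distance, by means of a continuity equation. Its velocity field solves an elliptic problem weighted by the posterior, and a Poincar\'e inequality bounds the energy of the solution. An extension operator is also a family of probability measures that has to depend on a point in a Lipschitz way, and we build it from a posterior-weighted elliptic problem that resembles theirs. A posterior on an arbitrary finite set has no useful Poincar\'e inequality. Our equation has a zeroth-order term, and we bound the energy with an explicit competitor. The competitor is where Bayesian conditioning pays off: given a noisy observation of the position, every scalar Lipschitz function is close to a function of small energy.

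\subsection{Related works}

Naor and Rabani \cite[Section 1.2]{NR} asked for a finite-dimensional version of Ball's theorem. The proposed bound is $Km^{1/p-1/q}$, with $K$ depending only on $p$, $q$, the Markov type $p$ constant of the domain and the metric Markov cotype $q$ constant of the target. For Hilbert domains, where $p=2$, inequality \eqref{main} answers their question for all $q\ge6$, with an absolute constant, and gives a smaller exponent when $q>6$. We have not seen the sharpness of \eqref{classical} posed in exactly the form considered here. The previous lower bound for $\ell_q$-valued maps has exponent $(q-2)/q^2$ (Naor \cite{Naor01}, Lee and Naor \cite[Lemma 1.13]{LN}; see \cite[Section 1.3]{NR}). Our examples follow \cite{Naor01,Kal} in using maps that oscillate below the scale of a net. Almost extensions were introduced by Bourgain \cite{Bou}.

Several tools are borrowed. The minimax reduction to a reversible Markov chain, and smoothing along that chain, are due to Ball \cite{Ball}. Gluing across scales is a Whitney-type argument, as in \cite{JLS,LN}. We use the regularization of Lasry and Lions \cite{LL}, and the value of the $2$-summing norm of the identity found by Garling and Gordon \cite{GG}. The proof of \eqref{mainpoly} adapts the exponential mechanism \cite{MT} and the median mechanism \cite{RR} from differential privacy.

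\subsection{Organization of the paper}

Section \ref{sec:approach} describes the four steps of the approach. Section \ref{sec:main} states the upper bounds, first for general targets and then for polyhedral ones. Section \ref{sec:app} gives the sharp trade-off for almost extensions and the lower bounds, and Section \ref{sec:disc} discusses what remains open. All proofs are in the appendix.

\section{A new approach to Lipschitz extension}\label{sec:approach}

Throughout, $|\cdot|$ is the Hilbert norm, $\|\cdot\|$ is the norm of a finite-dimensional space $Z$, and $C$ denotes a universal constant whose value may change. The first step replaces the extension problem by a problem at one scale.

\begin{defi}
Let $X\subset H$ and $r>0$. A map $f:X\to Z$ is \emph{$r$-coarse} if $\|f(x)-f(y)\|\le|x-y|+r$ for all $x,y\in X$. The pair $(H,Z)$ has \emph{property $A(L,\kappa)$} if, for every finite $X\subset H$, every $r>0$ and every $r$-coarse $f:X\to Z$, there is an $L$-Lipschitz map $F:X\to\conv f(X)$ with $\|F(x)-f(x)\|\le\kappa r$ on $X$.
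\end{defi}

\begin{lm}\label{lm:glue}
Assume $A(L,\kappa)$. Then the conclusion of $A(L,\kappa)$ also holds for infinite $X$, with the closed convex hull, and $\ee(H,Z)\le69\max\{L,\kappa,1\}$.
\end{lm}

From now on $X$ is finite, so that we may assume $X\subset\R^n$ with $n\le\dim H$, and $f:X\to Z$ is $r$-coarse.

The second step regards $x\in X$ as the parameter of a statistical model $(q_x)_{x\in X}$, a family of probability densities on a $\sigma$-finite measure space. For each observation $\omega$ we choose a map $u_\omega:X\to\conv f(X)$, measurably in $\omega$, and we put
\begin{equation}\label{defF}
F(x)=\int u_\omega(x)\,q_x(\omega)\ud\omega,\qquad
D(x)^2=\int\|u_\omega(x)-f(x)\|^2q_x(\omega)\ud\omega .
\end{equation}
Clearly $\|F(x)-f(x)\|\le D(x)$. An increment of $F$ comes partly from the variation of $u_\omega$ and partly from the change in the law of the observation. These are measured by
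\[
V(x,y)=\int\big(u_\omega(y)-u_\omega(x)\big)\min\{q_x,q_y\}\ud\omega,\qquad
\theta(x,y)^2=4\int(\sqrt{q_x}-\sqrt{q_y})^2\ud\omega .
\]

\begin{lm}\label{lm:split}
For all $x,y\in X$,
\begin{equation}\label{split}
\|F(y)-F(x)\|\le\|V(x,y)\|+\theta(x,y)\big(D(x)+D(y)+r\big)+|x-y| .
\end{equation}
\end{lm}

Our basic model is the Gaussian shift. For $\sigma>0$, let $p_x$ be the density of $N(x,\sigma^2\mathrm{Id})$ on $\R^n$, and write $w$ for the observation. Then
\begin{equation}\label{gauss}
\sqrt{p_xp_y}=e^{-|x-y|^2/(8\sigma^2)}\,p_{(x+y)/2},\qquad\text{so that}\qquad\theta(x,y)\le|x-y|/\sigma .
\end{equation}

The third step chooses $u_w$ by solving an elliptic problem weighted by the posterior. Let $\pi$ be a strictly positive prior on $X$, so that the posterior given $w$ is proportional to $\pi(x)p_x(w)$. Let $\beta$ be a probability vector on the unordered pairs $e=\{x,y\}$ of distinct points of $X$, and write $|e|=|x-y|$. For $u:X\to\R$ define
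\[
c_w(x,y)=\frac{\beta_e}{|e|^2}\min\{p_x(w),p_y(w)\},\qquad
\En_w(u)=\sum_{e=\{x,y\}}c_w(x,y)\big(u(y)-u(x)\big)^2,
\]
and $\|u\|_w^2=\sum_x\pi(x)p_x(w)u(x)^2$. Given $T>0$ and $h:X\to\R$, let $u=R_wh$ be the solution of
\begin{equation}\label{elliptic}
\pi(x)p_x(w)\big(u(x)-h(x)\big)=T\sum_{y\ne x}c_w(x,y)\big(u(y)-u(x)\big),\qquad x\in X .
\end{equation}
This is one implicit time step of a discrete continuity equation over the posterior, with a velocity field of gradient form.

\begin{lm}\label{lm:res}
The matrix $R_w$ is well defined, stochastic and continuous in $w$. For all $g,h:X\to\R$,
\begin{equation}\label{competitor}
\En_w(R_wh)\le T^{-1}\|g-h\|_w^2+\En_w(g).
\end{equation}
Moreover,
\begin{equation}\label{displacement}
\int\sum_{x,z}\pi(x)p_x(w)R_w(x,z)\,|x-z|^2\ud w\le2T .
\end{equation}
\end{lm}

The fourth step supplies the competitor $g$ in \eqref{competitor}. We regularize $h$, and replace its value at $x$ by the value at the observed point $w$ of the tangent plane at $x$. The first-order variation in $x$ then cancels.

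\begin{lm}\label{lm:tangent}
Let $h:X\to\R$ be $r$-coarse. There are functions $h^w:X\to\R$, affine in $w\in\R^n$, with the following properties.
\begin{enumerate}
\item[i)] If $w\sim p_x$, then $h^w(x)-h(x)$ is Gaussian, with mean in $[-2r,2r]$ and variance at most $\sigma^2$.
\item[ii)] If $w\sim p_{(x+y)/2}$, then $h^w(y)-h^w(x)$ is Gaussian, with mean at most $|x-y|^2/(4r)$ in absolute value and variance at most $\sigma^2|x-y|^2/r^2$.
\item[iii)] $\int\big(h^w(y)-h^w(x)\big)^2\sqrt{p_xp_y}\ud w\le\sigma^2|x-y|^2/r^2$.
\end{enumerate}
\end{lm}

Thus conditioning on $w$ reduces the slope of a scalar function from $1$ to $\sigma/r$. The price is the factor $1/\sigma$ in \eqref{gauss}.

\section{Main results}\label{sec:main}

\subsection{Arbitrary finite-dimensional targets}

\begin{thm}\label{thm:almost}
Let $H$ be a Hilbert space and $Z$ an $m$-dimensional normed space. For every $t\ge1$, the pair $(H,Z)$ has property $A\big(3\sqrt m/t+17t^2,\,5t\big)$.
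\end{thm}

The choice $t=m^{1/6}$ gives $A(20m^{1/3},5m^{1/6})$, and Lemma \ref{lm:glue} yields our main result.

\begin{cor}\label{cor:main}
For every Hilbert space $H$ and every $m$-dimensional normed space $Z$, one has $\ee(H,Z)\le1400\,m^{1/3}$.
\end{cor}

To prove Theorem \ref{thm:almost} we take $q_x=p_x$ and $u_w=R_wf$ in \eqref{defF}. By the minimax theorem it is enough to bound the terms of \eqref{split} on average with respect to $\beta$. We consider them in turn.

\subsubsection{First term on the right-hand side of \eqref{split}}

The operator $R_w$ is linear, so \eqref{competitor} may be applied to each functional of $f$ with its own competitor. The dimension of $Z$ enters only in passing from functionals to the norm.

\begin{prp}\label{prp:first}
With $q_x=p_x$ and $u_w=R_wf$,
\[
\sum_{e=\{x,y\}}\beta_e\frac{\|V(x,y)\|}{|e|}\le\sqrt m\left(\frac{4r^2+\sigma^2}{T}+\frac{\sigma^2}{r^2}\right)^{1/2}.
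\]
\end{prp}

\subsubsection{Second term on the right-hand side of \eqref{split}}

This term is controlled by the distance travelled by the posterior dynamics, and does not involve $m$.

\begin{prp}\label{prp:second}
With $q_x=p_x$ and $u_w=R_wf$, one has $\sum_x\pi(x)D(x)^2\le2r^2+4T$.
\end{prp}

Up to lower-order terms, the Lipschitz constant is therefore a sum of three quantities: $\sqrt m\,r/\sqrt T$, $\sqrt m\,\sigma/r$ and $\sqrt T/\sigma$. Their product is $m$, which explains the exponent $1/3$.

\subsection{Polyhedral targets}

If the norm of $Z$ is determined by $N$ functionals, then Lemma \ref{lm:tangent} can be applied to all of them at once, at a logarithmic cost. We then enlarge the observation until it determines $f(x)$ almost up to $r$. The map $u_\omega$ can be taken constant, and the first term in \eqref{split} vanishes.

\begin{thm}\label{thm:poly}
Let $Z$ be a nonzero subspace of $\ell_\infty^N$, let $H$ be a nonzero Hilbert space, and put $k=\min\{\dim H,\dim Z\}$ and $\lambda=\log(3kN)$. Then $(H,Z)$ has property $A(Ck^{1/4}\lambda^{3/2},C\lambda)$. In particular, $\ee(H,Z)\le Ck^{1/4}\lambda^{3/2}$.
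\end{thm}

\section{Applications and lower bounds}\label{sec:app}

Our lower bounds all come from one family of oscillating maps.

\begin{lm}\label{lm:osc}
Let $\|\cdot\|$ be a norm on $\R^M$ that is invariant under changes of sign of the coordinates and satisfies $\|u\|\ge\|u\|_\infty$. Let $a>0$, let $\xi_1,\dots,\xi_M\in\R^k$ have length at least $3/4$, and put $f(x)=(a\sin\langle\xi_j,x\rangle)_{j\le M}$. Write $\mathbf 1=(1,\dots,1)$.
\begin{enumerate}
\item[i)] If $F:\R^k\to\R^M$ is $(a/6)$-Lipschitz and $G$ is standard Gaussian in $\R^k$, then $\E\|F(G)-f(G)\|\ge a\|\mathbf 1\|/6$.
\item[ii)] Suppose that $\|f(x)-f(y)\|\le B\max\{r,|x-y|\}$ for all $x,y$, where $r\ge1$. Then there is $S\subset\R^k$, with at most $(3\sqrt k)^k$ points, on which $f$ is $B$-Lipschitz and which has the following property. If $f|_S$ has a $KB$-Lipschitz extension to $\R^k$ with $K\ge1$, then
\[
K\ge\frac{a}{30B}\min\{1,\|\mathbf 1\|/r\}.
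\]
\end{enumerate}
\end{lm}

\subsection{The optimal trade-off for almost extensions}

Let $\kappa_m(L)$ be the infimum of those $\kappa$ for which $(\ell_2,Z)$ has property $A(L,\kappa)$ for every $m$-dimensional $Z$.

\begin{prp}\label{prp:sharp}
If $20m^{1/3}\le L\le20\sqrt m$, then
\[
\frac{\sqrt m}{72L}\le\kappa_m(L)\le\frac{100\sqrt m}{L}.
\]
The lower bound holds for every $L\ge1$. Moreover, for each $m$ there is an $m$-dimensional normed space $Z$ with $\ee(\ell_2^m,Z)\ge m^{1/4}/60$.
\end{prp}

Thus Theorem \ref{thm:almost} is optimal, up to constants, for all $1\le t\le m^{1/6}$.

\subsection{Extension into $\ell_q$}

Choosing many random frequencies $\xi_j$ in a space of low dimension gives the following bound.

\begin{thm}\label{thm:lq}
Let $2<q<\infty$ and $\gamma=(q-2)/(4q-4)$. There is $c_q>0$ such that $\ee(\ell_2^k,\ell_q)\ge c_qk^{\gamma}$ for all $k$. The bound is witnessed by a set of at most $(3\sqrt k)^k$ points. Hence the loss in extending $\ell_q$-valued maps from $n$-point subsets of $\ell_2$ is at least $c_q'(\log n/\log\log n)^{\gamma}$ for large $n$.
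\end{thm}

Since $q^2-(4q-4)=(q-2)^2$, the exponent $\gamma$ is larger than $(q-2)/q^2$ for every $q>2$. It tends to $1/4$ as $q\to\infty$, whereas the earlier exponent tends to zero.

\section{Discussion}\label{sec:disc}

The supremum of $\ee(\ell_2,Z)$ over $m$-dimensional spaces lies between constant multiples of $m^{1/4}$ and $m^{1/3}$. Theorem \ref{thm:poly} suggests that $1/4$ is the right exponent. It would suffice to prove the upper bound of Proposition \ref{prp:sharp} down to $L$ of order $m^{1/4}$. The obstacle is the second term in \eqref{split}, which we bound by the full displacement of the posterior dynamics.

A second question is whether the dependence on $N$ can be removed from Theorem \ref{thm:poly}. This would determine the growth of the extension modulus of $\ell_2^n$ up to logarithmic factors. Lemma \ref{lm:tangent} treats one functional at a time, and our two ways of passing to the norm require either a small dimension or few functionals. Neither is available for a general Banach space.

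\appendix
\section{Proofs}

\subsection{Proof of Lemma \ref{lm:glue}}

For infinite $X$, the sets $\{z\in\overline{\conv}f(X):\|z-f(x)\|\le\kappa r\}$ are compact. The Lipschitz constraints are closed in their product, and any finitely many of them can be met. Tychonoff's theorem gives the first claim. By the same argument, for the second claim it suffices to extend a $1$-Lipschitz map $f$ from a nonempty set $S$ to a finite set $X\supset S$.

Put $\Lambda=\max\{L,\kappa,1\}$. Let $s(x)$ be a point of $S$ nearest to $x$, and let $d(x)=|x-s(x)|$. On $X_j=\{x\in X:d(x)\le2^{j+2}\}$ the map $f\circ s$ is $2^{j+3}$-coarse. So there is a $\Lambda$-Lipschitz map $F_j:X_j\to Z$ with $\|F_j-f\circ s\|\le8\Lambda2^j$. Let $\chi_j$, $j\in\mathbb Z$, be the piecewise linear function that equals $1$ at $2^j$ and vanishes outside $(2^{j-1},2^{j+1})$. It is $2^{1-j}$-Lipschitz, and $\sum_j\chi_j=1$ on $(0,\infty)$. Put $F=f$ on $S$, and $F(x)=\sum_j\chi_j(d(x))F_j(x)$ elsewhere. Then $\|F(x)-f(s(x))\|\le16\Lambda d(x)$.

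Let $d(y)\le d(x)$. If $|x-y|\ge d(x)/2$, then
\[
\|F(x)-F(y)\|\le(16\Lambda+1)\big(d(x)+d(y)\big)+|x-y|\le69\Lambda|x-y| .
\]
Otherwise $d(y)>d(x)/2$. At most four indices $j$ have $\chi_j(d(x))>0$ or $\chi_j(d(y))>0$. Each of them satisfies $d(y)<2^{j+1}$, so that $x,y\in X_j$. Summing over these indices,
\[
F(x)-F(y)=\sum_j\chi_j(d(y))\big(F_j(x)-F_j(y)\big)+\sum_j\big(\chi_j(d(x))-\chi_j(d(y))\big)\big(F_j(x)-f(s(x))\big).
\]
The norm of this vector is at most $(\Lambda+4\cdot16\Lambda)|x-y|$. \qed

\subsection{Proof of Lemma \ref{lm:split}}

Write $q=\min\{q_x,q_y\}$, $\theta=\theta(x,y)$ and $\tau=1-\int q$. Then
\[
F(y)-F(x)=V(x,y)+\int\big(u_\omega(y)-f(y)\big)(q_y-q)-\int\big(u_\omega(x)-f(x)\big)(q_x-q)+\tau\big(f(y)-f(x)\big).
\]
Where $q_y>q_x$ we have $(q_y-q_x)^2/q_y\le4(\sqrt{q_y}-\sqrt{q_x})^2$. Hence $\int(q_y-q)^2/q_y\le\theta^2$, and the same holds with $x$ in place of $y$. By the Cauchy--Schwarz inequality, the two integrals in the display have norms at most $\theta D(y)$ and $\theta D(x)$, and $\tau\le\min\{1,\theta\}$. The last term therefore has norm at most $|x-y|+\theta r$. \qed

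\subsection{Proof of Lemma \ref{lm:res}}

Let $A_wu(x)=(\pi(x)p_x(w))^{-1}\sum_{y\ne x}c_w(x,y)(u(x)-u(y))$. This operator is self-adjoint for $\|\cdot\|_w$, and $\langle A_wu,u\rangle_w=\En_w(u)\ge0$. So $R_w=(I+TA_w)^{-1}$ exists, is self-adjoint, and is continuous in $w$. It fixes constants. Evaluating \eqref{elliptic} at a minimum point of $u$ shows that $h\ge0$ implies $u\ge0$. Thus $R_w$ is stochastic.

Equation \eqref{elliptic} is the Euler--Lagrange equation of the convex functional $\|u-h\|_w^2+T\En_w(u)$. Comparing its values at $R_wh$ and at $g$ gives \eqref{competitor}.

Since $1-(1+s)^{-1}\le s$ for $s\ge0$, the spectral theorem gives
\[
\sum_{x,z}\pi(x)p_x(w)R_w(x,z)\big(h(x)-h(z)\big)^2=2\langle h,(I-R_w)h\rangle_w\le2T\En_w(h).
\]
Sum this over the $n$ coordinate functions $h$. The right-hand side becomes $2T\sum_e\beta_e\min\{p_x(w),p_y(w)\}$, whose integral in $w$ is at most $2T$. \qed

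\subsection{Proof of Lemma \ref{lm:tangent}}

The function $h_0(x)=\min_{y\in X}(h(y)+|x-y|)$ is $1$-Lipschitz on $\R^n$, and $h-r\le h_0\le h$ on $X$. Following \cite{LL}, put
\[
h_1(z)=\inf_y\Big(h_0(y)+\frac{|y-z|^2}{4r}\Big),\qquad g(x)=\sup_z\Big(h_1(z)-\frac{|z-x|^2}{2r}\Big).
\]
Both functions are $1$-Lipschitz, with $h_0-r\le h_1\le h_0$ and $h_1\le g\le h_1+r/2$. So $|g-h|\le2r$ on $X$. The function $g(x)+|x|^2/(2r)$ is a supremum of affine functions, and so it is convex. Also,
\[
g(x)-\frac{|x|^2}{2r}=\sup_z\Big[\Big(h_1(z)-\frac{|z|^2}{4r}\Big)-\frac{|z-2x|^2}{4r}\Big]
\]
is concave, because the expression in square brackets is jointly concave in $(z,x)$. Hence $g$ is of class $C^1$, $|\nabla g|\le1$, and $\nabla g$ is $(1/r)$-Lipschitz.

Define $h^w(x)=g(x)+\langle\nabla g(x),w-x\rangle$. Property i) is immediate. With $c=(x+y)/2$,
\[
h^w(y)-h^w(x)=h^c(y)-h^c(x)+\langle\nabla g(y)-\nabla g(x),w-c\rangle .
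\]
By Taylor's formula, both $h^c(x)$ and $h^c(y)$ are within $|x-y|^2/(8r)$ of $g(c)$. This proves ii). With $\eta=|x-y|/\sigma$, ii) and \eqref{gauss} bound the integral in iii) by
\[
\frac{\sigma^2|x-y|^2}{r^2}\,e^{-\eta^2/8}\Big(1+\frac{\eta^2}{16}\Big)\le\frac{\sigma^2|x-y|^2}{r^2}.\qquad\qed
\]

\subsection{Proofs of Propositions \ref{prp:first} and \ref{prp:second}}

Orient each pair $e=\{x,y\}$ arbitrarily, and put $v_e=V(x,y)/|e|$. Let $\phi\in Z^*$ have norm at most one. Then $h=\phi\circ f$ is $r$-coarse, and $\phi\circ u_w=R_wh$. We use the Cauchy--Schwarz inequality together with $\int\min\{p_x,p_y\}\le1$, and then \eqref{competitor} with the competitor $h^w$:
\[
\sum_e\beta_e\phi(v_e)^2\le\int\En_w(R_wh)\ud w\le\frac1T\int\|h^w-h\|_w^2\ud w+\int\En_w(h^w)\ud w .
\]
By Lemma \ref{lm:tangent} i) and iii), and since $\min\{p_x,p_y\}\le\sqrt{p_xp_y}$, this is at most
\[
s^2:=\frac{4r^2+\sigma^2}{T}+\frac{\sigma^2}{r^2}.
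\]
Let $Y$ be the span of the vectors $v_e$ with $\beta_e>0$. Give $Y$ the Euclidean norm $|\cdot|_Y$ for which $\sum_e\beta_e\,v_e\otimes v_e$ is the identity. Then $\sum_e\beta_e|v_e|_Y^2=\dim Y\le m$. The restriction of $\phi$ to $Y$ has Euclidean norm $(\sum_e\beta_e\phi(v_e)^2)^{1/2}\le s$. Taking the supremum over $\phi$ gives $\|v\|\le s|v|_Y$ on $Y$. Therefore $\sum_e\beta_e\|v_e\|\le s\sqrt m$, which is Proposition \ref{prp:first}.

Since $R_w$ is stochastic and $f$ is $r$-coarse,
\[
\|u_w(x)-f(x)\|^2\le2r^2+2\sum_zR_w(x,z)|x-z|^2 .
\]
Multiply by $\pi(x)p_x(w)$, sum over $x$, integrate in $w$ and apply \eqref{displacement}. This gives Proposition \ref{prp:second}. \qed

\subsection{Proof of Theorem \ref{thm:almost}}

We may assume that $X$ has at least two points. Put $L=3\sqrt m/t+17t^2$. On the compact convex set $(\conv f(X))^X$, consider the finitely many continuous convex functions
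\[
F\mapsto\frac{\|F(x)-f(x)\|}{5tr},\qquad F\mapsto\frac{\|F(x)-F(y)\|}{L|x-y|}.
\]
We need an $F$ at which all of them are at most one. By the minimax theorem, it is enough to prove the following. For all probability vectors $\alpha$ on $X$ and $\beta$ on the pairs, some $F$ in this set satisfies
\begin{equation}\label{average}
\sum_x\alpha_x\|F(x)-f(x)\|\le5tr,\qquad\sum_{e=\{x,y\}}\beta_e\frac{\|F(x)-F(y)\|}{|e|}\le L .
\end{equation}
Choose
\[
\pi(x)=\frac13\Big(\alpha_x+\frac12\sum_{e\ni x}\beta_e+\frac1{|X|}\Big),\qquad\sigma=\frac rt,\qquad T=t^2r^2,
\]
and define $F$ by \eqref{defF}, with $q_x=p_x$ and $u_w=R_wf$. It takes values in $\conv f(X)$. Proposition \ref{prp:second} gives $\sum_x\pi(x)D(x)^2\le6t^2r^2$. Since $\alpha\le3\pi$, the first sum in \eqref{average} is at most $\sqrt{18}\,tr\le5tr$.

For the second sum we use \eqref{split}. By Proposition \ref{prp:first}, its first term contributes at most $\sqrt{6m}/t$. By \eqref{gauss} and the bound $\sum_{e\ni x}\beta_e\le6\pi(x)$, the other two terms contribute at most
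\[
\frac1\sigma\Big(6\sum_x\pi(x)D(x)+r\Big)+1\le6\sqrt6\,t^2+t+1\le17t^2 .
\]
This proves \eqref{average}. \qed

\subsection{Proof of Theorem \ref{thm:poly}}

Put $\sigma=r(k\lambda^2)^{-1/4}\le r$. Apply Lemma \ref{lm:tangent} to each of the $N$ coordinates of $f$, and write $f^w(x)\in\R^N$ for the resulting vector. We define a model whose observation consists of $w$, a rough location $\zeta$, and the transcript of a search. Let $x$ be the parameter. Draw $w\sim p_x$, and put $b=f^w(x)$.

\medskip\noindent\emph{The rough location.}
If $k=\dim H$, let $\iota(x)=x$ and $\zeta=w$, and let $d$ be the Euclidean distance. Otherwise, let $\iota=f$ and $\zeta=b+r\sqrt N\,W'$, with $W'$ an independent standard Gaussian vector in $\R^N$, and let $d$ be the $\ell_\infty$ distance. In both cases $\iota(X)$ lies in a subspace of dimension at most $k$, and
\[
\|f(x)-f(y)\|\le d(\iota x,\iota y)+r .
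\]
The random variable $\xi=d(\zeta,\iota x)$ satisfies $\E\xi^4\le(C_0kNr)^4$ for a universal $C_0\ge2$; in the second case this follows from Lemma \ref{lm:tangent} i). Put $\rho=(C_0kN)^2r$, so that $\E\xi^4\le\rho^2r^2$.

Fix $X_0\subset X$ that is mapped injectively by $\iota$ onto a maximal $r$-separated subset of $\iota(X)$. Let $\Cc$ consist of the points $c\in X_0$ with $d(\iota c,\zeta)\le\rho$, together with one point of $X_0$ minimizing $d(\iota c,\zeta)$. All ties are broken by a fixed ordering. A volume comparison gives $|\Cc|\le1+(1+4\rho/r)^k<2^K$ for a deterministic integer $K\le Ck\lambda$. Every $c\in\Cc$ has $d(\iota c,\zeta)\le\max\{\rho,\xi+r\}$, and hence
\begin{equation}\label{crude}
\|f(c)-f(x)\|\le\rho+2\xi+2r .
\end{equation}

\medskip\noindent\emph{The search.}
Put $\Delta=C_1\lambda r$, where $C_1$ is a universal constant fixed below. Start with the set $\Cc$ and perform at most $K$ rounds. In each round, let $\mu_j$ be a median of $f_j$ over the current set, for $j\le N$. Give each option $(j,\pm)$ the score $\pm(b_j-\mu_j)$, and give an extra option ``stop'' the score $3\Delta$. Draw an option with probability proportional to $\exp(\text{score}/r)$.

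If $(j,\pm)$ is drawn, keep only the points $c$ with $\pm(f_j(c)-\mu_j)>0$. This leaves at most half of the current set. If ``stop'' is drawn, output a point $\hat c\in\Cc$ minimizing $\|f(\hat c)-\mu\|_\infty$. If the current set becomes empty, or the rounds run out, output the first point of $\Cc$. The output is a function of the observation $\omega$, which records $w$, $\zeta$ and the options drawn. Let $u_\omega$ be the constant map $f(\hat c)$, so that $V=0$, and define $F$ and $D$ by \eqref{defF}.

\medskip\noindent\emph{Bound on $D$.}
The numbers $\rho/r$, $K$ and $N$ are at most $e^{C\lambda}$. We can therefore choose $C_1$ so that each of the following events has probability at most $(r/\rho)^2$:
\begin{enumerate}
\item[a)] $\|b-f(x)\|_\infty>\Delta-2r$;
\item[b)] in some round, the score of the option drawn is more than $\Delta$ below the maximal score.
\end{enumerate}
For a) we use Lemma \ref{lm:tangent} i) and the Gaussian tail bound. The probability of b) is at most $K(2N+1)e^{-\Delta/r}$.

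Suppose that neither event occurs and that $\xi\le\rho/2$. Take $x_0\in X_0$ with $d(\iota x_0,\iota x)\le r$. Then $x_0\in\Cc$ and $\|b-f(x_0)\|_\infty\le\Delta$. Any option $(j,\pm)$ that is drawn has score at least $2\Delta$, so $x_0$ is never discarded. Since $|\Cc|<2^K$, the option ``stop'' is eventually drawn. At that time all scores are at most $4\Delta$, that is, $\|b-\mu\|_\infty\le4\Delta$. Hence $\|f(\hat c)-\mu\|_\infty\le\|f(x_0)-\mu\|_\infty\le5\Delta$, and $\|f(\hat c)-f(x)\|\le10\Delta$.

In the remaining cases we use \eqref{crude}. The part of a) and b) on which $\xi\le\rho/2$ contributes at most $C\rho^2(r/\rho)^2$ to $D(x)^2$. The event $\xi>\rho/2$ contributes at most $C\,\E[\xi^2;\,\xi>\rho/2]\le C\,\E\xi^4/\rho^2\le Cr^2$. Altogether, $D(x)\le C\lambda r$.

\medskip\noindent\emph{Bound on $\theta$.}
Fix $x,y\in X$ and $w$, and put $\varepsilon_w=\|f^w(x)-f^w(y)\|_\infty/r$. We compare the conditional laws, given $w$, of the rest of the observation under the parameters $x$ and $y$. The relative entropy between the two laws of $\zeta$ is at most $\varepsilon_w^2/2$. Given the past, the two distributions in one round are proportional to $e^s$ and $e^{s'}$, with $\|s-s'\|_\infty\le\varepsilon_w$. By Hoeffding's lemma, their relative entropy is
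\[
\log\E e^{s'-s}-\E(s'-s)\le\varepsilon_w^2/2,
\]
where the expectations refer to the first distribution. By the chain rule, the total relative entropy is at most $(K+1)\varepsilon_w^2/2$. The Hellinger affinity of two laws is at least $\exp(-\frac12\,\text{relative entropy})$, by Jensen's inequality. With \eqref{gauss}, we obtain
\[
\theta(x,y)^2=8\Big(1-\int\sqrt{q_xq_y}\Big)\le\frac{|x-y|^2}{\sigma^2}+2(K+1)\int\varepsilon_w^2\sqrt{p_xp_y}\ud w .
\]
If $G_1,\dots,G_N$ are centered Gaussian variables of variance at most $v$, then $\E\max_jG_j^2\le4v\log(2N)$. Lemma \ref{lm:tangent} ii) and \eqref{gauss} therefore bound the last integral by
\[
\frac{\sigma^2|x-y|^2}{r^4}\,e^{-\eta^2/8}\Big(\frac{\eta^2}8+8\log(2N)\Big)\le C\lambda\,\frac{\sigma^2|x-y|^2}{r^4},\qquad\eta=\frac{|x-y|}\sigma .
\]
By the choice of $\sigma$, we get $\theta(x,y)\le Ck^{1/4}\lambda^{1/2}|x-y|/r$. Now \eqref{split} shows that $F$ is $Ck^{1/4}\lambda^{3/2}$-Lipschitz, while $\|F-f\|\le C\lambda r$. The last claim of the theorem follows from Lemma \ref{lm:glue}. \qed

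\subsection{Proof of Lemma \ref{lm:osc}}

Each coordinate $F_j$ is $(a/6)$-Lipschitz. Let $G'$ be the reflection of $G$ in the hyperplane $\xi_j^\perp$. Then
\[
\E[F_j(G)\sin\langle\xi_j,G\rangle]=\tfrac12\E[(F_j(G)-F_j(G'))\sin\langle\xi_j,G\rangle]\le\tfrac a{12}\E|G-G'|\le\tfrac a6 .
\]
On the other hand, $\E\sin^2\langle\xi_j,G\rangle=(1-e^{-2|\xi_j|^2})/2\ge1/3$. Hence $\E|f_j(G)-F_j(G)|\ge a/6$ for every $j$. The norm is convex, and monotone in the absolute values of the coordinates. So i) follows from Jensen's inequality.

For ii), let $S$ be a maximal $r$-separated subset of the ball of radius $\sqrt k$ about the origin. It has at most $(1+2\sqrt k/r)^k\le(3\sqrt k)^k$ points, and $f$ is $B$-Lipschitz on it. Also,
\[
\E\operatorname{dist}(G,S)\le r+\E(|G|-\sqrt k)_+\le r+\frac{\E(|G|^2-k)_+}{\sqrt k}\le2r .
\]
Let $F$ be a $KB$-Lipschitz extension of $f|_S$. Then $\|F(x)-f(x)\|\le(KB+B)\operatorname{dist}(x,S)+Br$, and so $\E\|F(G)-f(G)\|\le5KBr$. By i), either $KB>a/6$ or $5KBr\ge a\|\mathbf 1\|/6$. \qed

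\subsection{Proof of Proposition \ref{prp:sharp}}

For the upper bound, take $t=20\sqrt m/L\in[1,m^{1/6}]$ in Theorem \ref{thm:almost}. Then $t^2\le\sqrt m/t$, so that $3\sqrt m/t+17t^2\le L$.

For the lower bounds, take $k=M=m$ in Lemma \ref{lm:osc}, let the $\xi_j$ be the coordinate vectors, and use the norm $\|u\|=\max\{\|u\|_\infty,|u|/a\}$. Then $\|f(x)-f(y)\|\le\max\{2a,|x-y|\}$ and $a\|\mathbf 1\|\ge\sqrt m$.

First choose $a=6L$, so that $f$ is $12L$-coarse on $\R^m$. If $A(L,\kappa)$ holds, then Lemma \ref{lm:glue} and Lemma \ref{lm:osc} i) give $12L\kappa\ge\sqrt m/6$. Next choose $a=m^{1/4}$, $r=2a$ and $B=1$. Then $\|\mathbf 1\|/r\ge1/2$, and Lemma \ref{lm:osc} ii) gives $K\ge m^{1/4}/60$. \qed

\subsection{Proof of Theorem \ref{thm:lq}}

By adjusting $c_q$ we may assume that $k$ is large in terms of $q$. Put $a=k^\gamma$, $r=\sqrt k/a\ge1$ and $M=\lceil r^q\rceil$. The value of $\gamma$ ensures that $a=r^{1-2/q}$, and we have $r\le M^{1/q}\le2r$.

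Let $\Gamma$ be an $M\times k$ matrix of independent standard Gaussian variables, and let $G$ be standard Gaussian in $\R^M$. Chevet's inequality, in the form due to Gordon \cite{Gor}, states that for every norm $\|\cdot\|_Y$ on $\R^M$,
\[
\E\sup_{|v|\le1}\|\Gamma v\|_Y\le\E\|G\|_Y+\sqrt k\sup_{|u|\le1}\|u\|_Y .
\]
We apply it to $\|u\|_Y=\inf\{|u'|/\sqrt k+\|u''\|_q/M^{1/q}:u=u'+u''\}$. The right-hand side is then at most $\sqrt q+1\le2\sqrt q$.

Let $\xi_1,\dots,\xi_M$ be the rows of $\Gamma/\sqrt k$. For large $k$, all of them have length at least $3/4$ with probability greater than $1/2$, because $M\le2k^{q/2}$. By Markov's inequality, we can fix $\Gamma$ such that this holds and also $\|\Gamma v\|_Y\le4\sqrt q\,|v|$ for all $v$. Thus, for every $v$,
\[
(\langle\xi_j,v\rangle)_{j\le M}=u'+u'',\qquad|u'|\le4\sqrt q\,|v|,\qquad\|u''\|_q\le8\sqrt q\,|v|/a .
\]
Let $f$ be as in Lemma \ref{lm:osc}, and take $v=x-y$. Then $|f_j(x)-f_j(y)|\le a\min\{2,|u_j'|\}+a|u_j''|$. Therefore
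\[
\|f(x)-f(y)\|_q\le2a|u'|^{2/q}+8\sqrt q\,|v|\le8\sqrt q\,\big(r^{1-2/q}|v|^{2/q}+|v|\big)\le16\sqrt q\,\max\{r,|v|\}.
\]
Since $\|\mathbf 1\|_q\ge r$, Lemma \ref{lm:osc} ii) gives $K\ge k^\gamma/(480\sqrt q)$. The space $\ell_q^M$ is the range of a norm-one projection of $\ell_q$, so the bound also holds for extensions with values in $\ell_q$. For the last claim, take the largest $k$ with $(3\sqrt k)^k\le n$. \qed

\end{document}
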